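\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathcal H}
\newcommand{\G}{\mathrm G}
\newcommand{\bG}{\overline{\G}}
\newcommand{\zk}{\mathcal O}
\newcommand{\Af}{\mathbb A_{\mathrm f}}
\newcommand{\f}{\mathfrak f}
\newcommand{\M}{\overline M}

\begin{document}

\title{Volumes of hyperbolic manifolds of even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volume of a hyperbolic manifold $M$ of even dimension $n$ is proportional to $|\chi(M)|$, and for $n\le 6$ this number is known to take every positive integer value. We show that for $n=8$ and $n=10$ it takes all but finitely many. In every even dimension we realize all large multiples of an explicit product of numerators of Bernoulli numbers, and we prove that this product divides the Euler characteristic of every arithmetic hyperbolic manifold. Both results come from working one place at a time in Prasad's volume formula.
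\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

By a \emph{hyperbolic manifold} we mean a connected complete Riemannian manifold of curvature $-1$ and finite volume, not necessarily orientable. In even dimension $n=2m$ the Gauss--Bonnet formula reads
\[
\vol(M)=\tfrac12\vol(S^n)\,|\chi(M)|.
\]
To find the \emph{volume spectrum}, that is, the set of volumes of hyperbolic $n$-manifolds, is thus to decide which positive integers have the form $|\chi(M)|$. The answer is known for $n=2$, $4$ and $6$, where they all do. In this paper we solve the problem up to a finite set for $n=8$ and $n=10$, and we show that an arithmetic obstruction appears from $n=12$ on. With $B_j$ the Bernoulli numbers, put
\[
N_m=\prod_{i=1}^m \operatorname{numerator}\bigl(|B_{2i}|/2i\bigr).
\]
This is an odd integer. Its first values are given in Table~\ref{tab:values}.

\begin{theorem}
\label{thm:spectrum}
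Let $n=2m\ge4$. Every sufficiently large multiple of $N_m$ is equal to $|\chi(M)|$ for some non-compact hyperbolic $n$-manifold $M$. If $n\equiv 0$ or $2 \pmod 8$, then $M$ can be chosen arithmetic.
\end{theorem}

\begin{table}[t]
\centering
\begin{tabular}{ll}
$n\le 10$: & $N_m=1$;\\[3pt]
$n=12,\ 14$: & $N_m=691$;\\[3pt]
$n=16$: & $N_m=691\cdot3617$;\\[3pt]
$n=18$: & $N_m=691\cdot3617\cdot43867$.
\end{tabular}
\medskip
\caption{The integer $N_m$ in low dimensions $n=2m$}
\label{tab:values}
\end{table}

Our starting point is the idea that Emery~\cite{Eme12} used to produce many lattices of equal covolume. An arithmetic lattice can be prescribed independently at each finite place, and the factor that a place contributes to Prasad's formula~\cite{Pra89} remembers little of the choice made there: non-conjugate local subgroups may contribute the same factor. We apply this to open pro-$q$ subgroups. Up to a power of $q$ they all contribute the same factor, even when they lie in non-isomorphic forms of the group. So the non-split place that reciprocity may force on us can be put at the prime $q$ used to remove torsion, at no further cost. By varying $q$ we obtain arithmetic manifolds whose Euler characteristics have greatest common divisor $N_m$. We then glue these together.

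The number $N_m$ cannot be lowered by a better choice of arithmetic manifolds, over any number field. This is a special case of the next theorem. For a symmetric space $X$, an \emph{arithmetic $X$-manifold} is the quotient of $X$ by a torsion-free arithmetic lattice. The lattice need not be cocompact, nor a congruence subgroup.

\begin{theorem}
\label{thm:divisibility}
Let $X$ be the symmetric space of a non-compact Lie group whose complexified Lie algebra is simple of type $\mathrm B_m$ or $\mathrm C_m$, with $m\ge2$.
\begin{enumerate}
\item The Euler characteristic of every arithmetic $X$-manifold is divisible by $N_m$.
\item If $X$ is the hyperbolic space $\Hy^{2m}$, then $N_m$ is the greatest common divisor of these Euler characteristics. Moreover, an odd prime that divides the Euler characteristics of all compact arithmetic $\Hy^{2m}$-manifolds must divide $N_m$.
\end{enumerate}
\end{theorem}

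The difficulty in the first assertion is that the numerators of zeta values can be cancelled by their denominators. Over $\Q$ this happens for the prime $37$ in dimension $36$. Over suitable number fields it happens for $691$ in dimension $12$. We show that each such loss is made up for: by a local factor of Prasad's formula, by a finite subgroup of the lattice, or by an additional factor in the zeta values that comes from the places above the prime in question.

\medskip

In terms of volumes the two theorems give the following. We write $v_n=\frac12\vol(S^n)$.

\begin{cor}
\label{cor:volumes}
Let $n=2m\ge 4$.
\begin{enumerate}
\item For $n=8$ and $n=10$, the volume spectrum of hyperbolic $n$-manifolds consists of all positive multiples of $v_n$, with at most finitely many exceptions.
\item For $n\equiv0,2\pmod 8$, the volumes of arithmetic hyperbolic $n$-manifolds are the positive multiples of $N_mv_n$, with at most finitely many exceptions.
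\item For every $n$, the volumes of arithmetic hyperbolic $n$-manifolds generate the group $N_mv_n\Z$. In particular, for $n\ge12$ all their Euler characteristics are divisible by $691$.
\end{enumerate}
\end{cor}

When $X$ is not a real hyperbolic space, the arithmeticity theorems of Margulis, Corlette and Gromov--Schoen make the word ``arithmetic'' superfluous in Theorem~\ref{thm:divisibility}. For instance, $691$ divides the Euler characteristic of every quaternionic hyperbolic manifold of finite volume and real dimension at least $20$.

We do not determine the finite exceptional sets in Corollary~\ref{cor:volumes}. For $n\ge12$ we also leave open whether some non-arithmetic hyperbolic manifold has an Euler characteristic not divisible by $N_m$.

The volume spectrum was found for $n=4$ by Ratcliffe and Tschantz~\cite{RT00}, and for $n=6$ by Everitt, Ratcliffe and Tschantz~\cite{ERT12}. Both proofs use side-pairings of right-angled polytopes. For $n\ge8$ the earlier results known to us concern particular manifolds, such as those of~\cite{RT97} and~\cite{EH09}, and lower bounds~\cite{Bel04}. Bernoulli numerators are visible in Siegel's formula for the covolume of $\mathrm O(n,1;\Z)$; see~\cite{RT97}. Emery~\cite{Eme14} used the numerators of zeta values of finitely many fields to exclude compact arithmetic hyperbolic manifolds with $|\chi|=2$ for $n>4$. The link between finite subgroups and denominators of zeta values goes back to Serre~\cite{Ser71} and Brown~\cite{Bro74}. Our choice of the primes $q$, and the wreath products of Section~\ref{ss:wreath}, are those in the theorems of Minkowski and Schur; see~\cite{Ser07}. The hypersurfaces of Section~\ref{sec:proof-1} are Millson's~\cite{Mil76}, and the gluing is that of Gromov and Piatetski-Shapiro~\cite{GPS88}.

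\section{Arithmetic lattices and Euler characteristic}
\label{sec:lattices}

We use~\cite{PR94} for arithmetic groups and~\cite{Tit79} for Bruhat--Tits theory.

\subsection{}
\label{ss:setting}

Let $X$ be as in Theorem~\ref{thm:divisibility}, and let $X_u$ be its simply connected compact dual. A commensurability class of arithmetic lattices acting on $X$ is given by a totally real field $k$ and a simply connected $k$-group $\G$ of type $\mathrm B_m$ or $\mathrm C_m$. This group is compact at all real places but one, where its symmetric space is $X$. Its center is $\{\pm1\}$. We write $\pi\colon\G\to\bG$ for the map onto the adjoint group. All lattices of the class lie in $\bG(k)$.

For a finite place $v$, let $\zk_v$ be the valuation ring of $k_v$, and $\f_v$ the residue field, of order $q_v$. A family $K=(K_v)$ of compact subgroups $K_v\subset\G(k_v)$ is \emph{coherent} when $\prod_vK_v$ is open in $\G(\Af)$. We then put $\Lambda_K=\G(k)\cap\prod_vK_v$. By strong approximation $\G(k)$ is dense in $\G(\Af)$, and therefore
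\begin{equation}
\label{eq:index}
[\Lambda_K:\Lambda_{K'}]=\prod_v\,[K_v:K'_v]
\end{equation}
whenever $K'_v\subset K_v$ for all $v$.

\subsection{}
\label{ss:prasad}

Let $P_v\subset\G(k_v)$ be a parahoric subgroup, and let $\M_v$ be the reductive $\f_v$-group attached to it. Denote by $|\M_v(\f_v)|'$ the part of $|\M_v(\f_v)|$ that is prime to $q_v$, and set
\[
\lambda_v=\frac{\prod_{i=1}^m(q_v^{2i}-1)}{|\M_v(\f_v)|'}.
\]
We have $\lambda_v=1$ if $P_v$ is hyperspecial. For a group with torsion, $\chi$ denotes the rational Euler characteristic.

\begin{theorem}[Harder, Prasad]
\label{thm:prasad}
For every coherent family $P$ of parahoric subgroups,
\[
|\chi(\Lambda_P)|=\chi(X_u)\,\prod_{i=1}^m\frac{|\zeta_k(1-2i)|}{2^{[k:\Q]}}\,\prod_v\lambda_v .
\]
\end{theorem}

This is~\cite[Theorem~3.7]{Pra89}, rewritten with the functional equation of $\zeta_k$ and the Gauss--Bonnet formula of~\cite{Har71}; see~\cite[\S4]{BP89}. In the following consequence, the structure of $\G$ at the place $w$ affects only the exponent $c$.

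\begin{lemma}
\label{lem:pro-q}
Let $w$ be a place of odd residue characteristic $q$. Let $K$ be a coherent family such that $K_v$ is hyperspecial for $v\ne w$, and $K_w$ is the product of $\{\pm1\}$ and a pro-$q$ group. Then there is an integer $c\ge0$ such that
\[
|\chi(\pi(\Lambda_K))|=\chi(X_u)\,q^c\,\prod_{i=1}^m\frac{(q_w^{2i}-1)\,|\zeta_k(1-2i)|}{2^{[k:\Q]}}.
\]
\end{lemma}

\begin{proof}
Choose a parahoric subgroup $P_w$ containing $K_w$. It is an extension of $\M_w(\f_w)$ by a pro-$q$ group, so $[P_w:K_w]=\frac12q^c|\M_w(\f_w)|'$. Apply Theorem~\ref{thm:prasad} and~\eqref{eq:index}. Dividing by the center doubles the Euler characteristic.
\end{proof}

\section{Zeta values and finite $p$-groups}
\label{sec:zeta}

This section is needed only for Theorem~\ref{thm:divisibility}. We fix an odd prime $p$, and keep $k$ and $\G$ as above.

\subsection{}
\label{ss:zeta}

Let $F$ be a finite extension of $\Q$ or of $\Q_p$. The image of its $p$-adic cyclotomic character has the form $\mu_e\times(1+p^s\Z_p)$, where $e=e(F)$ divides $p-1$ and $s=s(F)\ge1$. For $j\ne0$ the group $H^0(F,\Q_p/\Z_p(j))$ has order $p^{\omega_j(F)}$, where
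\[
\omega_j(F)=\begin{cases}s+\ord_pj&\text{if } e\mid j,\\ 0&\text{otherwise.}\end{cases}
\]
If $F$ is totally real then $e(F)$ is even. For even $j>0$, a theorem of Wiles~\cite{Wil90} (see also~\cite[VI.8]{Wei13}) states that $H^2(\zk_k[1/p],\Z_p(j))$ is finite and that
\begin{equation}
\label{eq:wiles}
\ord_p\zeta_k(1-j)=\ord_p\bigl|H^2(\zk_k[1/p],\Z_p(j))\bigr|-\omega_j(k).
\end{equation}
By von Staudt's theorem, $p^{\omega_j(\Q)}$ is the $p$-part of the denominator of $\zeta(1-j)=-B_j/j$. So the order of $H^2(\Z[1/p],\Z_p(j))$ is the $p$-part of its numerator.

\begin{lemma}
\label{lem:zeta}
We have
\[
\sum_{i=1}^m\ord_p\zeta_k(1-2i)\ \ge\ \ord_pN_m-\sum_{i=1}^m\omega_{2i}(k)+\sum_{w\mid p}\sum_{i=1}^m\omega_{2i-1}(k_w).
\]
\end{lemma}

\begin{proof}
Let $j=2i$ and $D=\Q_p/\Z_p(1-j)$. Denote by $S(k)$ the kernel of the map $H^1(\zk_k[1/p],D)\to\bigoplus_{w\mid p}H^1(k_w,D)$. Since $1-j$ is odd, $D$ has no non-zero invariants over a totally real field. Poitou--Tate duality~\cite[Ch.~VIII]{NSW} thus gives an exact sequence
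\[
0\to S(k)^\vee\to H^2(\zk_k[1/p],\Z_p(j))\to\bigoplus_{w\mid p}H^0(k_w,D)^\vee\to0 .
\]
For $k=\Q$ the last term vanishes, so that $|S(\Q)|$ is the $p$-part of the numerator of $B_j/j$. The Galois closure $k'$ of $k$ is totally real, hence $H^0(k',D)=0$. By inflation--restriction, the restriction map $S(\Q)\to S(k)$ is then injective. Now use~\eqref{eq:wiles} and sum over $i$.
\end{proof}

\subsection{}
\label{ss:characters}

Let $A$ be a finite $p$-group. As $p$ is odd, no non-trivial irreducible character of $A$ is self-dual. We call a character of $A$ \emph{admissible} if it is self-dual of degree $2m$. It then contains the trivial character an even number of times.

Let $\rho$ be the standard representation of $\G$ over an algebraically closed extension of $k$. Its trace is defined over $k$. By the \emph{character} of a homomorphism $\varphi\colon A\to\G$ we mean $\tr\rho\varphi$ in type $\mathrm C_m$, and $\tr\rho\varphi-1$ in type $\mathrm B_m$. In both cases it is admissible.

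The space of $\rho\varphi$ is the orthogonal sum of the fixed subspace and of pairs of dual, totally isotropic, isotypic components. Also, a homomorphism from $A$ to $\SO_{2m+1}$ lifts uniquely to $\Spin_{2m+1}$. It follows that, over an algebraically closed field, the conjugacy classes of homomorphisms $A\to\G$ correspond bijectively to the admissible characters. It also follows that the centralizer of $\varphi(A)$ is a Levi subgroup of $\G$. In particular it is connected and reductive.

\begin{lemma}
\label{lem:local}
Let $v\nmid p$ be a finite place and $P_v\subset\G(k_v)$ a parahoric subgroup. Then $\ord_p\lambda_v\ge0$. If $\theta$ is a faithful admissible character of $A$ with values in $k_v$, there are a subgroup $A_v\subset A$ with $\ord_p[A:A_v]\le\ord_p\lambda_v$ and a homomorphism $A_v\to P_v$ of character $\theta|_{A_v}$.
\end{lemma}

\begin{proof}
We first show that any admissible $k_v$-valued character of a $p$-group $B$ comes from a homomorphism $B\to\Sp_{2m}(\zk_v)$. The ring $\zk_v[B]$ is a product of matrix algebras over unramified extensions of $\zk_v$. So the character is afforded by a direct sum of irreducible lattices, each determined by its own character. The trivial summands, and those that are not self-dual, can be grouped in dual pairs. Such a pair carries an invariant unimodular alternating form.

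Let $L$ be one of the remaining summands, with endomorphism ring $\zk'$. As $L$ is self-dual, it has an invariant unimodular bilinear form $\beta$, and $\beta(z,y)=\beta(uy,z)$ for a unit $u\in\zk'$. The adjoint involution $x\mapsto\bar x$ of $\zk'$ is induced by inversion in $B$. It is non-trivial, because the absolutely irreducible constituents of $L$ are not self-dual. Since $\zk'$ is unramified, it is non-trivial on the residue field. Hence $x-u\bar x$ is a unit for some $x\in\zk'$, and the alternating form
\[
\beta(xy,z)-\beta(xz,y)=\beta((x-u\bar x)y,z)
\]
is unimodular. This proves the claim.

Now let $S$ be a Sylow $p$-subgroup of $P_v$. It is finite, and its order is the $p$-part of $|\M_v(\f_v)|$. By the claim, $S$ and $A$ both embed in $\Sp_{2m}(\zk_v)$ with their given characters. After conjugation they lie in a common Sylow $p$-subgroup $S'$, whose order is the $p$-part of $\prod_i(q_v^{2i}-1)$. Thus $\ord_p[S':S]=\ord_p\lambda_v$, and we take $A_v=A\cap S$.
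\end{proof}

\subsection{}
\label{ss:cohomology}

We recall two results of Galois cohomology. Let $Y$ be a homogeneous space of $\G$, defined over $k$, with connected reductive geometric stabilizers. The largest toric quotient of a stabilizer has a canonical $k$-form $T$. Borovoi~\cite[\S7]{Bor93} proved:
\begin{enumerate}
\item[(B)] If $T$ is anisotropic at a finite place $w$, then $Y(k_w)\ne\emptyset$. If moreover $Y(k_v)\neq\emptyset$ for all places $v$, then $Y(k)\ne\emptyset$.
\end{enumerate}
Next let $Z$ be a connected reductive $k$-group. Write $C$ (resp. $C_v$) for the torsion subgroup of the coinvariants of its algebraic fundamental group under the absolute Galois group of $k$ (resp. $k_v$). Kottwitz~\cite[Theorem~1.2 and Proposition~2.6]{Kot86} proved:
\begin{enumerate}
\item[(K)] There are natural maps $H^1(k_v,Z)\to C_v$, which are bijective for finite $v$. An element of $\bigoplus_vH^1(k_v,Z)$ comes from $H^1(k,Z)$ if and only if the sum of its images in $C$ is zero.
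\end{enumerate}
In the next proof an anisotropic place removes both obstructions. This device is familiar for embeddings of tori; see for example~\cite{PR09}.

\begin{lemma}
\label{lem:global}
Suppose that $e(k_w)$ is even for every $w\mid p$. Let $P$ be a coherent family of parahoric subgroups, and $\theta$ an admissible character of $A$ with values in $k$. Assume that $\theta$ is the character of a homomorphism $A\to\G(k_v)$ for each real place $v$, and of a homomorphism $\varphi_v\colon A\to P_v$ for each finite place $v\nmid p$. Then $\theta$ is the character of a homomorphism $A\to\Lambda_P$.
\end{lemma}

\begin{proof}
Let $Y$ be the $k$-variety of homomorphisms $A\to\G$ of character $\theta$. By Section~\ref{ss:characters} it is a homogeneous space of the kind considered in (B). The rational character space of $T$ is spanned by the determinants $\det_\psi$ on the isotypic components, where $\psi$ runs over the non-trivial constituents of $\theta$. We have $\det_{\bar\psi}=\det_\psi^{-1}$, and the Galois group permutes the $\det_\psi$ as it permutes the $\psi$. For $w\mid p$ the cyclotomic character of $k_w$ takes the value $-1$, because $e(k_w)$ is even. So some element of the local Galois group acts by $-1$ on the characters of $T$, and $T$ is anisotropic over $k_w$. By (B), $Y$ has points at all places above $p$, and then a rational point $\varphi$.

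Let $Z$ be the centralizer of $\varphi(A)$. For a field $F\supset k$, the $\G(F)$-orbits in $Y(F)$ are classified by the kernel of $H^1(F,Z)\to H^1(F,\G)$. For almost all $v$ we have $\varphi(A)\subset P_v$, and there we may assume that $\varphi_v=\varphi$. For finite $v\nmid p$, let $\xi_v\in H^1(k_v,Z)$ be the class of $\varphi_v$. Fix a place $w\mid p$, and let $\xi_v$ be trivial at the real places and at the other places above $p$.

The connected center of $Z$ is anisotropic over $k_w$. The coinvariants of the fundamental group at $w$ are therefore finite, so that $C_w\to C$ is onto. By (K) there is a class $\xi\in H^1(k,Z)$ that localizes to $\xi_v$ for all $v\ne w$. Its image in $H^1(k,\G)$ is trivial at the real places, hence trivial by the Hasse principle~\cite[Theorem~6.6]{PR94}. We obtain a point $\varphi'\in Y(k)$ that is $\G(k_v)$-conjugate to $\varphi_v$ for every finite $v\nmid p$.

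At a place $v\mid p$ the finite group $\varphi'(A)$ lies in some parahoric subgroup. Its image in the reductive quotient is a $p$-group, and thus lies in a Borel subgroup. So $\varphi'(A)$ lies in an Iwahori subgroup, and is $\G(k_v)$-conjugate into $P_v$. We conclude that the set of $g\in\G(\Af)$ with $g\varphi'(A)g^{-1}\subset\prod_vP_v$ is non-empty. It is open, so it meets $\G(k)$ by strong approximation.
\end{proof}

\section{Proof of Theorem~\ref{thm:spectrum}}
\label{sec:proof-1}

In this section $k=\Q$ and $X=\Hy^n$, so that $\chi(X_u)=2$. The letter $q$ stands for a prime with $q>n+1$ and $q\equiv5\pmod8$. A \emph{hypersurface} is always connected, totally geodesic, properly embedded and of finite volume.

\subsection{}
\label{ss:forms}

For a positive integer $d$, let $V_d$ be the space $\Q^{n+1}$ with the quadratic form
\[
-2x_0^2+x_1^2+\dots+x_{n-1}^2+d\,x_n^2 .
\]
Let $L=\Z^{n+1}$, let $\mathbf e$ be the last basis vector, and put $U=\mathbf e^\perp$. The quadratic space $U$ does not depend on $d$. Its signed discriminant is $\delta=\pm2$.

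The group $\Spin(V_d)$ splits over $\Q_\ell$ exactly when the Brauer class $c(d)$ of the even Clifford algebra is trivial at $\ell$. We have $c(d)=c(1)+(d,\delta)$; see~\cite[Ch.~V]{Lam05}. The class $c(1)$ is trivial at all odd primes. It is trivial over $\R$ if and only if $n\equiv0,2\pmod8$, and by reciprocity the same holds over $\Q_2$. The quaternion algebra $(q,\delta)$ ramifies exactly at $2$ and $q$. We set
\[
d=1\ \text{ if } n\equiv0,2\pmod 8,\qquad d=q\ \text{ otherwise},
\]
and $V=V_d$. In both cases $\G=\Spin(V)$ is split at every prime $\ell\ne q$. Since $n$ is even, $\bG(\R)=\SO(V)(\R)$ is the full isometry group of $\Hy^n$. Its identity component consists of the elements of positive spinor norm.

\subsection{}
\label{ss:Mq}

We choose compact open subgroups $\overline K_\ell\subset\bG(\Q_\ell)$ as follows. For odd $\ell\ne q$ we take the hyperspecial group $\SO(L\otimes\Z_\ell)$. For $\ell=2$ we take any hyperspecial subgroup. The spaces $V\otimes\Q_2$ for different $q$ are identified by rescaling $\mathbf e$, and we use the same $\overline K_2$ for all of them. Finally, for an integer $a\ge1$, we let $\overline K_q$ be the subgroup of $\SO(L\otimes\Z_q)$ defined by $\gamma\equiv1\pmod{q^a}$. It is a torsion-free pro-$q$ group.

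Put $\Gamma_q=\bG(\Q)\cap\prod_\ell\overline K_\ell$, and let $\Gamma_q^+$ be its subgroup of elements of trivial spinor norm. The quotients
\[
M_q=\Gamma_q\backslash\Hy^n,\qquad M_q^+=\Gamma_q^+\backslash\Hy^n
\]
are arithmetic hyperbolic manifolds. They are non-compact, as $V$ is isotropic.

For $\ell\ne q$ the spinor norms of $\overline K_\ell$ are the classes of units, and those of $\overline K_q$ are trivial. So the spinor norms of $\Gamma_q$ lie in $\{\pm1\}$. The value $-1$ occurs. Indeed, some $g\in\bG(\Q)$ has spinor norm $-1$, because $V$ is isotropic. As $-1$ is a square in $\Q_q$, we have $g\in\pi(\G(\Af))\prod_\ell\overline K_\ell$, and strong approximation shows that $\pi(\G(\Q))g$ meets $\Gamma_q$. Hence $[\Gamma_q:\Gamma_q^+]=2$. Lemma~\ref{lem:pro-q} applies to $\Gamma_q^+$, with $K_\ell=\pi^{-1}(\overline K_\ell)$, and yields
\begin{equation}
\label{eq:Mq}
|\chi(M_q)|=\tfrac12|\chi(M_q^+)|=q^c\prod_{i=1}^m(q^{2i}-1)\frac{|B_{2i}|}{4i}.
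\end{equation}
Only the exponent $c$ depends on $a$.

\subsection{}
\label{ss:hypersurface}

Let $H\subset\Hy^n$ be the hyperplane orthogonal to $\mathbf e$. The stabilizer $\Delta_q$ of $\mathbf e$ in $\Gamma_q^+$ is an arithmetic subgroup of $\SO(U)$. We put $\Sigma_q=\Delta_q\backslash H$.

\begin{lemma}
\label{lem:hypersurface}
For $a$ large enough, $\Sigma_q$ is a two-sided non-separating hypersurface of $M_q^+$. The image of $H$ in $M_q$ is then also a hypersurface, and cutting along it produces one or two boundary components, each isometric to $\Sigma_q$.
\end{lemma}

\begin{proof}
There is a power $b$ of $2$, independent of $a$, such that $b\gamma\mathbf e\in L$ for all $\gamma\in\Gamma_q$. So $(\gamma\mathbf e,\mathbf e)\in d+b^{-1}q^a\Z$. If $q^a>2bd$, this number is either equal to $d$ or greater than $d$ in absolute value. Therefore $\gamma H$ is disjoint from $H$ unless $\gamma\mathbf e=\mathbf e$. An element fixing $\mathbf e$ preserves the sides of $H$ exactly when it preserves the two halves of the light cone, that is, when it lies in $\Gamma_q^+$. This proves everything except that $\Sigma_q$ is non-separating.

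The translates of $H$ accumulate at every point at infinity. So each component of $\Hy^n\setminus\Gamma_q^+H$ has at least two walls $\gamma_1H\neq\gamma_2H$. There are at most two components modulo $\Gamma_q^+$. For large $a'\ge a$ we thus have $\gamma_1\mathbf e\not\equiv\gamma_2\mathbf e\pmod{q^{a'}}$ for some pair of walls of each component. In the regular covering of level $a'$, every component of the complement of the preimage of $\Sigma_q$ is then adjacent to two different lifts of $\Sigma_q$. The dual graph is finite and has no vertex of valence one, so it contains a cycle. Hence some lift is non-separating. The deck group is transitive on the lifts, so they all are. Replace $a$ by $a'$.
\end{proof}

From now on we fix such an exponent $a=a(q)$ for each $q$.

\subsection{}
\label{ss:gcd}

By von Staudt's theorem, $B_{2i}/4i$ has the same numerator as $B_{2i}/2i$, and its denominator is
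\[
2^{3+\ord_2i}\prod_{p\text{ odd},\ (p-1)\mid 2i}p^{1+\ord_pi}.
\]
This number divides $q^{2i}-1$. The quotient is odd, since $q\equiv5\pmod8$. It is prime to an odd prime $p$ whenever $q$ is a primitive root modulo $p^2$. By~\eqref{eq:Mq}, $|\chi(M_q)|/N_m$ is an odd integer, and it is prime to $p$ under the same condition.

Choose a first prime $q_1$. For each prime $p$ dividing $|\chi(M_{q_1})|/N_m$, Dirichlet's theorem provides a further prime $q$ that is a primitive root modulo $p^2$. We obtain distinct primes $q_1,\dots,q_t$ with
\begin{equation}
\label{eq:gcd}
\gcd\bigl(\chi(M_{q_1}),\dots,\chi(M_{q_t})\bigr)=N_m .
\end{equation}

\subsection{}
\label{ss:chain}

The hypersurfaces $\Sigma_{q_j}$ need not be isometric, so we link them to a common one. Put $\mathfrak n=\prod_jq_j^{a(q_j)}$. Let $\Delta_0$ be the group of elements of $\Delta_{q_j}$ that are congruent to $1$ modulo $\mathfrak n$. By our choice of the groups $\overline K_\ell$, this subgroup of $\SO(U)(\Q)$ does not depend on $j$. Put $\Sigma_0=\Delta_0\backslash H$.

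\begin{lemma}
\label{lem:chain}
Let $q\in\{q_1,\dots,q_t\}$. There is a sequence $\Sigma_q=\Sigma^{(1)},\dots,\Sigma^{(h)}=\Sigma_0$ with the following property: for each $i<h$, some finite covering of $M_q^+$ contains $\Sigma^{(i)}$ and $\Sigma^{(i+1)}$ as disjoint two-sided hypersurfaces, each of them non-separating.
\end{lemma}

\begin{proof}
Let $F$ be the reduction of $\Gamma_q^+$ modulo $\mathfrak n$, and $D\subset F$ the image of $\Delta_q$. For $q_j\ne q$, strong approximation shows that $F$ acts on $L/q_jL$ through $\Omega_{n+1}(\mathbb F_{q_j})$, hence irreducibly. By Nakayama's lemma the orbit of $\mathbf e$ generates $L/q_j^{a(q_j)}L$. An element lying in all conjugates of $D$ fixes this orbit pointwise, for each such $j$. It is also trivial modulo $q^{a(q)}$, so it is the identity of $F$.

Put $D_1=D$. As long as $D_i\ne1$, we can therefore choose $g_i\in\Gamma_q^+$ such that $D_{i+1}=D\cap g_i^{-1}D_ig_i$ has smaller order than $D_i$. We end with $D_h=1$. Let $\Sigma^{(i)}$ be the quotient of $H$ by the preimage of $D_i$ in $\Delta_q$. In the covering of $M_q^+$ defined by $D_i$, the hyperplanes $H$ and $g_iH$ project to lifts of $\Sigma_q$ that are isometric to $\Sigma^{(i)}$ and $\Sigma^{(i+1)}$. They have different volumes, so they are distinct, hence disjoint.

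Finally, some loop of $M_q^+$ crosses $\Sigma_q$ exactly once. A power of it lifts to a loop that meets any given lift of $\Sigma_q$, and crosses it always in the same direction. So every lift is non-separating.
\end{proof}

\subsection{}
\label{ss:gluing}

Let $M$ be a hyperbolic manifold with a two-sided non-separating hypersurface $\Sigma$. Let $M'$ be another one, with a hypersurface $\Sigma'$ such that cutting along $\Sigma'$ creates a boundary component isometric to $\Sigma$. We recover $M'$ from the cut manifold by a free isometric involution of its boundary. Now cut $M$ along $\Sigma$. Attach one of the two resulting copies of $\Sigma$ to the given boundary component, let the other copy take the place of that component, and close up by the same involution. We call this \emph{inserting $M$ into $M'$}.

The result is connected, and it is complete because $n\ge3$; see~\cite[\S2.10]{GPS88}. Its volume is $\vol(M)+\vol(M')$, so $|\chi|$ is additive. It contains a two-sided copy of $\Sigma$, as well as all hypersurfaces of $M$ and $M'$ that avoid $\Sigma$ and $\Sigma'$.

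We start with $M_{q_1}^+$ and insert, one after the other, the coverings given by Lemma~\ref{lem:chain} for $q_1$. This produces a manifold containing $\Sigma_{q_1}$ and $\Sigma_0$. For each $j\ge2$ we then insert the coverings for $q_j$ in the reverse order, beginning at $\Sigma_0$. We arrive at a manifold $W$ that contains disjoint two-sided copies of $\Sigma_{q_1},\dots,\Sigma_{q_t}$. Its Euler characteristic is a multiple of $N_m$.

By Lemma~\ref{lem:hypersurface} we can also start with the manifold obtained by inserting $M_{q_1}^+$ into $M_{q_1}$. The same steps then give a manifold $W'$ with the same properties, and
\[
|\chi(W')|=|\chi(W)|+|\chi(M_{q_1})| .
\]
Thus $|\chi(W)|/N_m$ and $|\chi(W')|/N_m$ have different parities.

For any integers $b_j\ge0$ we may insert $b_j$ copies of $M_{q_j}^+$ into $W$ or $W'$. This increases $|\chi|$ by $2\sum_jb_j|\chi(M_{q_j})|$. By~\eqref{eq:gcd} these sums include all large multiples of $2N_m$. So every large multiple of $N_m$ is realized by a non-compact hyperbolic manifold.

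Suppose now that $n\equiv0,2\pmod8$. Then $V=V_1$ for all $q$. All the groups $\Gamma_q$ lie in the arithmetic lattice $\Gamma_*$ formed by the elements of $\bG(\Q)\cap\overline K_2$ that are integral at the odd primes. Each identification of hypersurfaces used above, together with their sides, is induced by an element of $\Gamma_*$. The covering maps of the pieces to $\Gamma_*\backslash\Hy^n$ therefore fit together, and the manifolds we have built are arithmetic. This proves Theorem~\ref{thm:spectrum}.

\section{Proof of Theorem~\ref{thm:divisibility}}
\label{sec:proof-2}

Let $\Gamma\subset\bG(k)$ be a torsion-free arithmetic lattice, with $k$ and $\G$ as in Section~\ref{ss:setting}. Since $N_m$ is odd, the first assertion amounts to $\ord_p\chi(\Gamma)\ge\ord_pN_m$ for every odd prime $p$.

\subsection{}
\label{ss:reduction}

The group $\bG(k)/\pi(\G(k))$ embeds in $k^\times/(k^\times)^2$. So the index of $\Gamma\cap\pi(\G(k))$ in $\Gamma$ is a power of $2$. The preimage $\Gamma'$ of $\Gamma$ in $\G(k)$ is an arithmetic group without elements of order $p$. It is relatively compact in each $\G(k_v)$ with $v$ finite, so it lies in $\Lambda_P$ for some coherent family $P$ of parahoric subgroups. Theorem~\ref{thm:prasad} gives
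\begin{equation}
\label{eq:valuation}
\begin{split}
\ord_p\chi(\Gamma)={}&\sum_{i=1}^m\ord_p\zeta_k(1-2i)\\
&+\ord_p\chi(X_u)+\sum_{v\nmid p}\ord_p\lambda_v+\ord_p[\Lambda_P:\Gamma'] .
\end{split}
\end{equation}
Here we used that $\lambda_v$ is a $p$-adic unit for $v\mid p$. By Lemma~\ref{lem:local}, all terms in the second line are non-negative.

Put $e=e(k)$, $s=s(k)$ and $r=\lfloor2m/e\rfloor$. As $e$ is even and prime to $p$, we have
\begin{equation}
\label{eq:denominator}
\sum_{i=1}^m\omega_{2i}(k)=rs+\ord_p(r!).
\end{equation}
In view of Lemma~\ref{lem:zeta}, this is the amount that we have to make up for.

\subsection{}
\label{ss:odd}

Suppose first that $e'=e(k_w)$ is odd for some place $w\mid p$. Then $2e'$ divides $e$, and $s(k_w)\ge s$. The $r$ odd integers $e',3e',\dots,(2r-1)e'$ are all smaller than $2m$. Hence
\[
\sum_{i=1}^m\omega_{2i-1}(k_w)\ \ge\ rs+\ord_p\bigl(1\cdot3\cdots(2r-1)\bigr)\ \ge\ rs+\ord_p(r!),
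\]
where the second step uses $1\cdot3\cdots(2r-1)=2^{-r}\binom{2r}{r}\,r!$. By Lemma~\ref{lem:zeta} and~\eqref{eq:denominator}, the first line of~\eqref{eq:valuation} is already at least $\ord_pN_m$.

\subsection{}
\label{ss:wreath}

Suppose now that $e(k_w)$ is even for all $w\mid p$. The field $E=k(\mu_p)$ has degree $e$ over $k$ and contains $\mu_{p^s}$. Let $A_0$ be a Sylow $p$-subgroup of the wreath product $\mu_{p^s}\wr\mathfrak S_r$, so that $\ord_p|A_0|$ is the number~\eqref{eq:denominator}. This group acts faithfully on the $k$-vector space $E^r\oplus k^{2m-er}$, with trivial action on the second summand. The character $\theta$ of this action has values in the totally real field $k$, and so it is admissible.

For each finite place $v\nmid p$, Lemma~\ref{lem:local} gives a subgroup $A_v\subset A_0$ that maps to $P_v$ with character $\theta|_{A_v}$. We have $A_v=A_0$ for almost all $v$.

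At a real place, $\theta$ is the character of a homomorphism from $A_0$ to the complex group, and therefore of one to the compact real form. This is all we need at the places where $\G$ is compact. At the remaining place it makes $A_0$ act on $X_u$. Counting the simplices of an equivariant triangulation orbit by orbit, we find a point whose stabilizer $A_\infty$ satisfies $\ord_p[A_0:A_\infty]\le\ord_p\chi(X_u)$. The spaces $X_u$ and $X$ have the same isotropy group. So $A_\infty$ maps to the non-compact real form, with character $\theta|_{A_\infty}$.

Let $A$ be the intersection of $A_\infty$ and all the $A_v$. Then
\[
\ord_p|A|\ \ge\ rs+\ord_p(r!)-\ord_p\chi(X_u)-\sum_{v\nmid p}\ord_p\lambda_v .
\]
By Lemma~\ref{lem:global} there is a homomorphism $A\to\Lambda_P$ of character $\theta|_A$. It is injective, since $\theta$ is faithful. As $\Gamma'$ has no $p$-torsion, $A$ acts freely on $\Lambda_P/\Gamma'$, and $|A|$ divides $[\Lambda_P:\Gamma']$. The second line of~\eqref{eq:valuation} is thus at least $rs+\ord_p(r!)$. By Lemma~\ref{lem:zeta} and~\eqref{eq:denominator}, the first line is at least $\ord_pN_m-rs-\ord_p(r!)$. This proves the first assertion.

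\subsection{}
\label{ss:compact}

For $X=\Hy^{2m}$, the value of the greatest common divisor now follows from~\eqref{eq:gcd}. It remains to find, for each odd prime $p\nmid N_m$, a compact arithmetic manifold whose Euler characteristic is prime to $p$.

Let $k$ be the subfield of $\Q(\mu_{p^2})$ of degree $p$. It is totally real and unramified outside $p$. Since $\Z[1/p]$ has $p$-cohomological dimension $2$, corestriction identifies the $\Gal(k/\Q)$-coinvariants of $H^2(\zk_k[1/p],\Z_p(2i))$ with $H^2(\Z[1/p],\Z_p(2i))$; see~\cite[Ch.~III]{NSW}. The latter group is zero for $i\le m$. As $\Gal(k/\Q)$ is a $p$-group, the former group is zero as well. By~\eqref{eq:wiles} we get $\ord_p\zeta_k(1-2i)=-\omega_{2i}(k)$ for $i\le m$.

Let $q$ be an odd prime that is a primitive root modulo $p^2$. There is a single place $w$ of $k$ above $q$, and $q_w=q^p$ generates topologically the image of the cyclotomic character of $k$. So $\ord_p(q_w^{2i}-1)=\omega_{2i}(k)$.

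Choose a quadratic form over $k$ that has signature $(2m,1)$ at one real place, is definite at the others, and whose spin group is split at every finite place other than $w$. It exists because the Hasse invariant at $w$ is left free. Apply Lemma~\ref{lem:pro-q} with a torsion-free pro-$q$ group at $w$. The lattice $\pi(\Lambda_K)$ is torsion-free, and it is cocompact because $k\neq\Q$. Its Euler characteristic is prime to $p$. This completes the proof of Theorem~\ref{thm:divisibility}.

\end{document}
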